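\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newcounter{intro}
\newtheorem{introtheorem}[intro]{Theorem}
\newtheorem{introcor}[intro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Prep}{Prep}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\ev}{ev}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}

\begin{document}

\title{Preperiodic points of expanding polynomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two expanding endomorphisms of an affine variety, over any field, have the same preperiodic points as soon as they share a Zariski dense set of them. A polynomial self-map of $\C^n$ is expanding when some iterate has \L ojasiewicz exponent greater than one at infinity, and this threshold is sharp. Such maps need not be polarizable, or even extend to an endomorphism of a projective compactification. The proof uses an inequality for Mahler measures in place of canonical heights.
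\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an endomorphism of a variety $X$ over an algebraically closed field $\K$, and let $\Prep(f)\subset X(\K)$ be the set of points with finite forward orbit. A basic problem of unlikely intersections asks how much of this set two different systems can share. Baker and DeMarco~\cite{BD} showed that two complex rational functions of degree at least two share either finitely many preperiodic points or all of them. For polarized endomorphisms of a projective variety, a Zariski dense set of common preperiodic points forces the two sets to agree. This is due to Yuan and Zhang~\cite{YZ1,YZ2} in characteristic zero and to Carney~\cite{Carney} over arbitrary fields.

Those proofs compare the canonical heights attached to ample eigenbundles. Beyond the polarized setting, rigidity theorems are known for automorphisms of affine surfaces, by Dujardin--Favre~\cite{DF} and Abboud~\cite{Abboud}, and there too a canonical height is available. For non-invertible polynomial maps in dimension two or more, the problem has to our knowledge remained open unless both maps are polarized on some compactification. We solve it for all maps that grow faster than linearly at infinity. We call these \emph{expanding} (Definition~\ref{def}). For a polynomial map of $\C^n$, the condition is that for some $m\ge1$ and $\lambda>1$,
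\[
\|f^m(x)\|\ge\|x\|^{\lambda}\qquad\text{outside a bounded set.}
\]

\begin{introtheorem}\label{main}
Let $f$ and $g$ be expanding endomorphisms of an affine variety $X$ over an algebraically closed field of any characteristic. If $\Prep(f)\cap\Prep(g)$ is Zariski dense in $X$, then $\Prep(f)=\Prep(g)$.
\end{introtheorem}

The condition $\lambda>1$ cannot be weakened to $\lambda\ge1$, nor replaced by the requirement that the topological degree exceed the other dynamical degrees. Indeed, on $\C^2$ the maps $(x,y^2)$ and $(x^2,xy^2)$ each share all pairs of roots of unity with $(x^2,y^2)$, but each has a whole line of preperiodic points.

Theorem~\ref{main} is a case of a statement about correspondences.

\begin{introtheorem}\label{corr}
Let $f$ and $g$ be expanding endomorphisms of affine varieties $X$ and $Y$ over $\K$. Let $Z$ be a variety with a finite surjective morphism $\pi:Z\to X$ and an arbitrary morphism $\psi:Z\to Y$. If $\pi^{-1}\Prep(f)\cap\psi^{-1}\Prep(g)$ is Zariski dense in $Z$, then
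\[
\pi^{-1}\Prep(f)\subset\psi^{-1}\Prep(g).
\]
\end{introtheorem}

For example, if a regular function on $X$ takes root of unity values on a Zariski dense subset of $\Prep(f)$, then its value at every point of $\Prep(f)$ is zero or a root of unity. There is also an analytic consequence.

\begin{introcor}\label{julia}
Two expanding polynomial maps of $\C^n$ with a Zariski dense set of common preperiodic points have the same filled Julia set.
\end{introcor}

Over $\overline\Q$ the proof extends to points of small height.

\begin{introtheorem}\label{small}
Let $f$ and $g$ be expanding endomorphisms of an affine variety $X$ over $\overline\Q$ with $\Prep(f)\ne\Prep(g)$, and let $h$ be the Weil height given by a closed embedding of $X$ in affine space. For every $c>0$ there is an $N\ge1$ such that
\[
\{x\in X(\overline\Q):h(f^N(x))\le c\ \text{ and }\ h(g^N(x))\le c\}
\]
is not Zariski dense.
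\end{introtheorem}

We do not bound the exceptional sets uniformly in $f$ and $g$. For recent work on uniformity for polarized systems, see~\cite{GT,GY,JY}.

\subsection{Expanding maps}
Varieties are integral throughout. For a tuple $a=(a_1,\dots,a_\kappa)$ in a field with an absolute value, we write
\[
\|a\|:=\max(1,|a_1|,\dots,|a_\kappa|).
\]

\begin{definition}\label{def}
An endomorphism $f$ of an affine variety $X$ is \emph{expanding} if there are a finite tuple $z=(z_i)$ of generators of $\K[X]$ and an $m\ge1$ such that each $z_i$ satisfies an equation
\begin{equation}\label{eq:exp}
z_i^e+\sum_{j=1}^eH_{ij}(z\circ f^m)\,z_i^{e-j}=0,
\end{equation}
where the $H_{ij}$ are polynomials over $\K$ with $\deg H_{ij}<j$.
\end{definition}

An expanding map is finite, hence surjective. The class contains every polynomial map of $\A^n$ whose components have degrees at least two, not necessarily equal, and whose leading forms have no common nontrivial zero. On $\C^n$, suitable iterates of expanding maps are polynomial-like in the sense of Dinh and Sibony~\cite{DS}. Example~\ref{ex} gives an expanding map of the plane that extends to no normal projective compactification.

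\subsection{An inequality for Mahler measures}
An expanding map can stretch different directions at different rates, so we have no ample eigenbundle to which the Hodge Index Theorem could be applied. We prove a maximum principle instead: roughly, a bound for a regular function on a dense Galois stable set of preperiodic points holds at every preperiodic point.

The tool is Proposition~\ref{ineq}, which bounds the Mahler measure of a function by its size on a dense set of points of bounded height, plus a multiple of its degree. We use it twice. In the coordinates given by a high iterate of $f$, any fixed function has small degree, and this yields a bound on average. A second application, to symmetric functions on the fibers of an iterate, turns the average bound into a pointwise one.

Proposition~\ref{ineq} belongs to the line of capacity arguments of Fekete~\cite{Fekete} and Chinburg~\cite{Chinburg}. It does the work that Yuan's arithmetic Siu inequality~\cite{Yuan} does in equidistribution theorems; sequences of heights appear in that setting in Gauthier~\cite{Gauthier} and Balla\"y--Sombra~\cite{BS}. The link between \L ojasiewicz exponents and characteristic polynomials is due to P\l oski~\cite{Ploski}. To handle arbitrary fields, we treat transcendental coefficients as extra coordinates over a global field and conclude with a Northcott property for finitely generated fields. This technique comes from Moriwaki~\cite{Moriwaki}, Yuan--Zhang~\cite{YZ2} and Carney~\cite{Carney}; we prove the form that we need.

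\subsection{Outline of paper}
Section~\ref{sec:exp} gives criteria for expansion. Section~\ref{sec:mahler} proves the inequality for Mahler measures, and Section~\ref{sec:max} derives the maximum principle. Section~\ref{sec:rigid} proves the four results stated above.

\section{Expanding endomorphisms}\label{sec:exp}

We will often use the fact that a root $\xi$ of $T^e+s_1T^{e-1}+\dots+s_e$ satisfies
\begin{equation}\label{eq:root}
|\xi|\le2\max_j|s_j|^{1/j},
\end{equation}
where the factor $2$ can be dropped for a non-archimedean absolute value.

\begin{lemma}\label{criteria}
Let $z$ generate $\K[X]$, and let $f$ be an endomorphism of $X$. The following are equivalent.
\begin{enumerate}
\item Each $z_i$ satisfies an equation \eqref{eq:exp} with $m=1$.
\item There is a $\lambda>1$ such that $\|z\circ f\|\ge\|z\|^\lambda$ for every absolute value on $\K(X)$ that is trivial on $\K$.
\end{enumerate}
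If $X=\A^n_\C$ with its standard coordinates, they are also equivalent to:
\begin{enumerate}
\item[(3)] There is a $\lambda>1$ such that $\|f(x)\|\ge\|x\|^\lambda$ outside a bounded subset of $\C^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:root}, (1) implies (2) and (3).

Assume (2), and choose integers $\alpha>\beta>0$ with $\alpha/\beta\le\lambda$. Let $U$ be a variable and let $S=\K[U,\,U^\alpha(z\circ f)]\subset\K(X)(U)$. If an absolute value on $\K(X)(U)$ is at most $1$ on $S$, then $\|z\circ f\|\le|U|^{-\alpha}$, so $|z_iU^\beta|\le1$. Thus $z_iU^\beta$ is integral over the finitely generated algebra $S$. Since $S$ is graded by the degree in $U$, there is an integral equation whose $j$-th coefficient is homogeneous of degree $j\beta$. That coefficient is $U^{j\beta}H_{ij}(z\circ f)$ with $\deg H_{ij}\le j\beta/\alpha<j$, which gives (1).

Assume (3). Then $f$ is proper, hence finite. The $j$-th coefficient of the characteristic polynomial of $z_i$ over $\C[f]$ is a polynomial $H_{ij}$ whose value at $x$ is, up to sign, the $j$-th elementary symmetric function of $z_i$ on $f^{-1}(x)$. So $H_{ij}(x)=O(\|x\|^{j/\lambda})$ and $\deg H_{ij}<j$.
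\end{proof}

\begin{example}\label{ex}
Criterion (2) holds with $\lambda=2$ when the components of $f:\A^n\to\A^n$ have degree at least two and their leading forms have no common nontrivial zero. It also holds with $\lambda=2$ for
\[
f(x,y)=(x^3y+y^2,\ xy^2+x^2).
\]
Indeed, if $|x|\le1<|y|$ or $|x|=|y|^2>1$, the first component has absolute value at least $\|(x,y)\|^2$. If $|x|>1$ and $|x|\ne|y|^2$, the second does.

Give $x$ and $y$ the weights $(1+\sqrt5)/2$ and $1$. The leading terms of $f$ are then $x^3y$ and $xy^2$, and $f$ multiplies both weights by $(5+\sqrt5)/2$. This number is therefore the growth rate of $\deg f^m$, and no positive power of it is an integer. An extension of $f$ to an endomorphism of a normal projective compactification would be finite and would permute the curves at infinity. Some iterate would then multiply each of them by an integer, and the growth rate of that iterate would be an integer. So no such extension exists.
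\end{example}

\section{Mahler measures}\label{sec:mahler}

In this section $k$ is $\Q$ or $\F_p(\theta)$. Its absolute values $|\cdot|_w$ are normalized so that $\prod_w|\alpha|_w=1$ for $\alpha\in k^\times$, and $\C_w$ is a completed algebraic closure of $k_w$.

For a nonzero polynomial $G$ over $\C$, let $M(G)$ be the mean of $\log|G|$ on the unit torus. Over a non-archimedean field, let $M(G)$ be the logarithm of the Gauss norm. We write $M_w$ to indicate the place. In both cases $M$ is additive on products, and $M(G)\ge\log|\alpha|$ when $\alpha$ is the leading coefficient of $G$ in a lexicographic order. Hence $\sum_wM_w(G)\ge0$ for $G$ over $k$, and for variables $U_0,\dots,U_\kappa$,
\begin{equation}\label{eq:linear}
\log\|a\|\le M(U_0+a_1U_1+\dots+a_\kappa U_\kappa)\le\log\|a\|+\log(\kappa+1).
\end{equation}

\subsection{Frames and tests}
Let $R$ be a finitely generated $k$-domain, and fix algebraically independent elements $t=(t_1,\dots,t_d)$ of $R$, where $d\ge0$.

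\begin{definition}
A \emph{frame} of $R$ is a tuple $y=(y_1,\dots,y_n)$ in $R$ such that $t,y$ are algebraically independent and $R$ is finite over $k[t,y]$.
\end{definition}

Let $y$ be a frame. Write $D$ for the degree of $R$ over $k[t,y]$ and $\Nm$ for the norm. At each place $w$ we define a random $k$-embedding $\sigma$ of $R$ into a valued field $\Omega_w$.
\begin{itemize}
\item If $w$ is non-archimedean, $\Omega_w$ is an algebraic closure of the rational function field $k(T,Y)$ in $d+n$ variables, with an extension of the Gauss norm at $w$.
\item If $w$ is archimedean, $\Omega_w=\C$ and $(T,Y)$ is a Haar random point of the unit torus in $\C^{d+n}$. Its coordinates are almost surely algebraically independent.
\end{itemize}
In both cases $\sigma$ is chosen uniformly among the embeddings with $\sigma(t,y)=(T,Y)$. We write $\E_{y,w}$ for the expectation and omit $\sigma$ from the notation. Thus for nonzero $u\in R$,
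\[
\E_{y,w}\log|u|=\frac1DM_w(\Nm u).
\]
If $R\subset R'$ is a finite extension of domains, all embeddings of $R$ have the same number of extensions to $R'$. So $\E_{y,w}$ may be computed on either ring.

Now give $k(T,Y)$ the absolute value $\exp(\deg_Y)$, which is trivial on $k(T)$, and extend it to an algebraic closure. The \emph{degree} of a tuple $a$ in $R$ with respect to $y$ is
\[
\delta_y(a):=\max_\sigma\log\|\sigma a\|,
\]
where $\sigma$ runs over the embeddings into this field with $\sigma(t,y)=(T,Y)$. The $j$-th coefficient of the characteristic polynomial of each $a_i$ lies in $k[t,y]$ and has degree at most $j\delta_y(a)$ in $y$.

For a $k$-homomorphism $x:R\to\overline k$, let $\E_{x,w}$ be the average over its conjugates $\sigma:R\to\C_w$.

\begin{definition}
A \emph{test} is a family $\E=(\E_w)$ of one of two kinds: $(\E_{y',w})$ for a frame $y'$, or $(\E_{x,w})$ for a point $x$ at which every $t_i$ is a root of unity. The \emph{height} of a tuple $a$ for this test is
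\[
h_\E(a):=\sum_w\E_w\log\|a\|.
\]
The test \emph{detects} $u\in R$ if $\sum_w\E_w\log|u|\ge0$.
\end{definition}

A test of the first kind detects every nonzero $u$. By the product formula, a test of the second kind detects $u$ whenever $x(u)\ne0$. For both kinds, $|\sigma t_i|=1$.

\subsection{The main inequality}

\begin{proposition}\label{ineq}
Let $y$ be a frame of $R$, let $a=(a_1,\dots,a_\kappa)$ be a tuple in $R$, let $v$ be a place, and let $c,\eta\ge0$. Suppose that every nonzero $u\in R$ is detected by some test $\E$ with $h_\E(y)\le c$ and $\E_v\log\|a\|\le\eta$. Then
\[
\E_{y,v}\log\|a\|\le2^{d+n}\big(2nc\,\delta_y(a)+\eta\big).
\]
\end{proposition}

The point is that the constant does not involve the degree $D$.

\begin{proof}
Put $\Lambda=k[t,y]$, $a_0=1$, $\delta=\delta_y(a)$ and $\mu=\E_{y,v}\log\|a\|$. Choose $\omega_1,\dots,\omega_D\in R$ linearly independent over $\Lambda$, and a nonzero $\Delta\in\Lambda$ with $\Delta R\subset\bigoplus\Lambda\omega_l$. Let $j$ be a large integer. Implied constants below are independent of $j$.

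\emph{Step 1: two spaces of functions.} Reducing by the characteristic polynomial expresses $a_i^j$ as a $\Lambda$-combination of $1,a_i,\dots,a_i^{D-1}$, with coefficients of degree $O(j)$ in $t$ and at most $j\delta$ in $y$. Let $A_i$ be the matrix of multiplication by $\Delta a_i^j$ in the basis $(\omega_l)$. Its entries lie in $\Lambda$, and there are positive integers
\[
L=O(j),\qquad L'=j\delta+O(1)
\]
bounding their degrees in $t$ and in $y$, respectively, for all $i$.

Let $W'$ be the $k$-space with basis the elements $t^\alpha y^\beta\omega_l$ with all $\alpha_i<L$ and all $\beta_i<L'$. Define $W$ in the same way with $2L$ and $2L'$. Their dimensions are $r'=DL^dL'^n$ and $r=2^{d+n}r'$. Multiplication by $\Delta a_i^j$ maps $W'$ into $W$.

\emph{Step 2: a large minor.} Let
\[
G(U,t,y):=\det\Big(\sum_{i=0}^\kappa U_iA_i\Big)=\Nm\Big(\Delta\sum_{i=0}^\kappa U_ia_i^j\Big).
\]
By \eqref{eq:linear}, $M_v(G)\ge D(j\mu+M_v(\Delta))$. We choose $\tau\in\C_v^{\kappa+1}$ with all $|\tau_i|=1$, and a product set $\Gamma\subset\C_v^{d+n}$ with $d$ factors of size $L$ and $n$ factors of size $L'$, such that
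\begin{equation}\label{eq:grid}
\sum_{\gamma\in\Gamma}\log|G(\tau,\gamma)|\ge\#\Gamma\cdot M_v(G)\ge r'j\mu-O(r).
\end{equation}
If $v$ is non-archimedean, take each factor of $\Gamma$ to consist of units with distinct residues. The residue field is infinite, so the residues of $\tau$ and of these units can be chosen so that $G$ attains its Gauss norm at every $(\tau,\gamma)$. If $v$ is archimedean, take each factor to be a rotation of the set of $L$-th or $L'$-th roots of unity. The mean of the left side of \eqref{eq:grid} over all rotations and all $\tau$ is $\#\Gamma\cdot M_v(G)$, so some choice works.

Let $\ev:W\otimes\C_v\to(\C_v^D)^\Gamma$ evaluate the $D$ coordinates at the points of $\Gamma$. If $v$ is archimedean, divide this map by $(\#\Gamma)^{1/2}$. The restriction of $\ev$ to $W'$ has determinant of absolute value $1$: it is unitary in the archimedean case, and is built from Vandermonde matrices with unit determinant otherwise. Every maximal minor of $\ev$ has absolute value at most $1$, by Hadamard's inequality or the ultrametric inequality.

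Let $\Phi:W'\otimes\C_v\to W\otimes\C_v$ be multiplication by $\Delta\sum\tau_ia_i^j$. Evaluation at $\gamma$ turns $\Phi$ into the matrix $\sum\tau_iA_i(\gamma)$, so
\[
|\det(\ev\circ\Phi)|=\prod_{\gamma\in\Gamma}|G(\tau,\gamma)|.
\]
By the Cauchy--Binet formula, some $r'\times r'$ minor of $\Phi$ has absolute value at least $2^{-r}$ times this product. Expand that minor by linearity in each column. At the cost of a factor $(\kappa+1)^{r'}$, we may replace the column of each basis element $b$ of $W'$ by a single vector $\Delta a_{i(b)}^jb$, which lies in $W$. Complete these $r'$ vectors by the basis elements of $W$ that correspond to the rows outside the minor. We obtain the columns of a matrix $Q\in\mathrm{GL}_r(k)$ with
\[
\frac1r\log|\det Q|_v\ge2^{-d-n}j\mu-O(1).
\]

\emph{Step 3: a small function.} Write $|u|_w$ for the maximum norm on $W=k^r$. By Minkowski's theorem on linear forms, or by Riemann--Roch on $\mathbb P^1$ if $k=\F_p(\theta)$, there is a nonzero $u\in W$ with
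\begin{equation}\label{eq:mink}
\log|Q^{-1}u|_v+\sum_{w\ne v}\log|u|_w\le-\frac1r\log|\det Q|_v+O(1)\le-2^{-d-n}j\mu+O(1).
\end{equation}

\emph{Step 4: applying a test.} Let $\E$ be a test as in the hypothesis that detects $u$. The elements $\Delta$ and $\omega_l$ are integral over $\Lambda$. Hence, whenever all $|\sigma t_i|=1$, their images under $\sigma$ are bounded by $B_w\|\sigma y\|^{C}$. Here $C$ and $B_w\ge1$ depend on neither $j$ nor $\E$, and $B_w=1$ for almost all $w$. Expanding $u$ in the monomial basis at $w\ne v$, and in the columns of $Q$ at $v$, gives
\begin{align*}
|\sigma u|&\le r_w\,|u|_w\,B_w\,\|\sigma y\|^{2nL'+C}&&(w\ne v),\\
|\sigma u|&\le r_v\,|Q^{-1}u|_v\,B_v^2\,\|\sigma y\|^{2nL'+2C}\,\|\sigma a\|^j&&(w=v),
\end{align*}
where $r_w=r$ for archimedean $w$ and $r_w=1$ otherwise. Take logarithms, apply $\E_w$, and sum over $w$. Since $\log r=O(\log j)$, inequality \eqref{eq:mink} yields
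\[
0\le-2^{-d-n}j\mu+2ncj\delta+j\eta+O(\log j).
\]
Divide by $j$ and let $j\to\infty$.
\end{proof}

\subsection{Values at a point}
If a domain $B\supset k[t]$ is finite over $k[t]$, the empty tuple is a frame of $B$. We denote its expectation by $\E_{\emptyset,w}$.

\begin{lemma}\label{value}
Let $y$ be a frame of $R$ of degree $D$, and let $\varphi:R\to B$ be a homomorphism of $k[t]$-algebras. Suppose that $\|\sigma\varphi(y)\|\le\rho$ almost surely for $\E_{\emptyset,v}$. Then for every tuple $a=(a_1,\dots,a_\kappa)$ in $R$,
\[
\E_{\emptyset,v}\log\|\varphi(a)\|\le D\Big(\E_{y,v}\log\|a\|+\log(\kappa+1)+n\,\delta_y(a)\log(2\rho)\Big).
\]
\end{lemma}

\begin{proof}
Let $\ell=U_0+\sum a_iU_i$ and $G=\Nm\ell\in k[U,t,y]$. The degree of $G$ in $y$ is at most $D\delta_y(a)$. By Cayley--Hamilton, $G$ is the product of $\ell$ and a polynomial over $R$ that is monic in $U_0$. So by \eqref{eq:linear}, with $M$ taken in the variables $U$,
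\[
\log\|\sigma\varphi(a)\|\le M\big(G(U,\sigma t,\sigma\varphi(y))\big).
\]
A complex polynomial $H$ of degree at most $e$ in $n$ variables satisfies
\[
\log|H(\xi)|\le M(H)+ne\log(2\|\xi\|)
\]
by Mahler's bounds for its coefficients~\cite{Mahler}. If $v$ is archimedean, apply this in the variables $y$ and integrate over $U$ and $t$. Otherwise use the ultrametric inequality. In both cases
\[
\E_{\emptyset,v}\log\|\varphi(a)\|\le M_v(G)+nD\,\delta_y(a)\log(2\rho).
\]
Finally, $M_v(G)\le D(\E_{y,v}\log\|a\|+\log(\kappa+1))$ by \eqref{eq:linear}.
\end{proof}

\section{A maximum principle for preperiodic points}\label{sec:max}

\subsection{Spreading out}
Let $X,Y,Z,f,g,\pi,\psi$ be as in Theorem~\ref{corr}, without the density hypothesis for now. Enlarging $\K$ is harmless for that theorem, so we assume that $\K$ contains $k=\Q$ or $k=\F_p(\theta)$.

Replace $f$ and $g$ by iterates so that \eqref{eq:exp} holds with $m=1$, for generators $z$ of $\K[X]$ and $z'$ of $\K[Y]$. This does not change their preperiodic points. Multiplying the equations by powers of $z_i$ or $z_i'$, we may assume that they all have the same degree $e\ge2$. Put $\lambda=e/(e-1)$. Choose a Noether normalization $y=(y_1,\dots,y_n)$ of $\K[X]$. Regard $\K[X]$ as a subring of $\K[Z]$ through $\pi$, and set
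\[
z^{(m)}=z\circ f^m,\qquad y^{(m)}=y\circ f^m,\qquad z'^{(m)}=z'\circ g^m\circ\psi.
\]
Let $A\subset\K$ be a finitely generated $k$-algebra containing the coefficients of:
\begin{itemize}
\item polynomials expressing $y$ and $z\circ f$ in terms of $z$, and $z'\circ g$ in terms of $z'$;
\item the equations \eqref{eq:exp} for $f$ and for $g$;
\item integral equations for $z$ over $\K[y]$ and for $z'^{(0)}$ over $\K[z]$.
\end{itemize}
Let $t=(t_1,\dots,t_d)$ be a Noether normalization of $A$ over $k$. Let $R$ be the integral closure of $A[z]$ in its fraction field, and put $R'=R[z'^{(0)}]\subset\K(Z)$. The injective endomorphism $f^*$ of $A[z]$ extends to $R$, and $R$ is finite over $f^*R$. Hence every $y^{(m)}$ is a frame of both $R$ and $R'$. We abbreviate
\[
\E_{m,w}=\E_{y^{(m)},w},\qquad\delta_m=\delta_{y^{(m)}}.
\]

Let $\sigma$ be a $k$-homomorphism from $R'$ to a field with an absolute value extending $w$, such that all $|\sigma t_i|\le1$. The coefficients listed above are integral over $k[t]$. Their images are therefore bounded independently of $\sigma$, and by $1$ for almost all $w$. Applying \eqref{eq:root} to \eqref{eq:exp} and iterating, we obtain for all $m,l\ge0$
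\begin{equation}\label{eq:contract}
\begin{aligned}
\log\|\sigma z^{(m)}\|&\le\lambda^{-l}\log\|\sigma z^{(m+l)}\|+c_w,\\
\log\|\sigma z'^{(m)}\|&\le\lambda^{-l}\log\|\sigma z'^{(m+l)}\|+c_w.
\end{aligned}
\end{equation}
The relations between $y$ and $z$ likewise give
\begin{equation}\label{eq:compare}
\log\|\sigma y^{(m)}\|\le C\log\|\sigma z^{(m)}\|+c_w,\qquad
\log\|\sigma z^{(m)}\|\le C\log\|\sigma y^{(m)}\|+c_w.
\end{equation}
The constants $C\ge1$ and $c_w\ge0$ do not depend on $\sigma$, $m$ or $l$, and $c_w=0$ for almost all $w$. If instead $\sigma$ is an embedding and the absolute value is trivial on $\sigma k(t)$, the same inequalities hold with $0$ in place of $c_w$. Put $c_0=(2C+1)\sum_wc_w$.

\begin{lemma}\label{bounds}
With this notation:
\begin{enumerate}
\item $\delta_m(P)\le C^2\delta_0(P)\lambda^{-m}$ for every $P\in R'$.
\item The test $\E_m=(\E_{m,w})$ satisfies $h_{\E_m}(y)\le c_0$ for every $m$.
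\item If the sequence $\sigma z^{(m)}$ takes finitely many values, then $\log\|\sigma y^{(m)}\|\le(C+1)c_w$ for all $m$. If $\sigma z'^{(m)}$ takes finitely many values, then $\log\|\sigma z'^{(m)}\|\le c_w$ for all $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The embeddings that define $\delta_m$ have $\log\|\sigma y^{(m)}\|\le1$, so $\log\|\sigma y\|\le C^2\lambda^{-m}$. The characteristic polynomial of $P$ over $k[t,y]$ gives $\log\|\sigma P\|\le\delta_0(P)\log\|\sigma y\|$, and (1) follows. The embeddings that define $\E_{m,w}$ have $\|\sigma y^{(m)}\|=1$, so $\log\|\sigma y\|\le(2C+1)c_w$, which is (2). For (3), let $l\to\infty$ in \eqref{eq:contract} and use \eqref{eq:compare}.
\end{proof}

Let $\zeta\in Z(\K)$. Evaluation at $\zeta$ is an $A$-homomorphism $A[z,z'^{(0)}]\to\K$. Since $R'$ is integral over this ring, we can choose an extension $\varphi_\zeta:R'\to\K$. Let $B_\zeta$ be its image.

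\begin{lemma}\label{finite}
If $\pi(\zeta)\in\Prep(f)$, then $B_\zeta$ is finite over $k[t]$.
\end{lemma}

\begin{proof}
The numbers $z_i^{(m)}(\zeta)$ form a finite set $S$. By \eqref{eq:exp}, the $e$-th power of each element of $S$ is a polynomial of degree less than $e$ in the elements of $S$, with coefficients in $A$. So $A[S]$ is spanned over $A$ by the monomials with all exponents less than $e$. Since $R'$ is finite over $A[z]$, the lemma follows.
\end{proof}

\subsection{From averages to points}

\begin{proposition}\label{max}
Let $P\in R'$, and suppose that $\E_{m,v}\log\|P\|\to0$ as $m\to\infty$. Then for every $\zeta\in\pi^{-1}\Prep(f)$,
\[
\E_{\emptyset,v}\log\|\varphi_\zeta(P)\|=0.
\]
\end{proposition}

\begin{proof}
Fix integers $l,q\ge1$, and let $N$ be the degree of $R'$ over $f^{l*}R$. Since $R$ is normal, the characteristic polynomial of $P^q$ for this extension has the form
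\[
T^N+f^{l*}(s_1)T^{N-1}+\dots+f^{l*}(s_N),\qquad s_i\in R.
\]
Put $J=N!$ and $b=(s_i^{J/i})_{1\le i\le N}$.

An embedding $\sigma$ of $R$ into an algebraically closed valued field induces the embedding $\sigma\circ(f^{l*})^{-1}$ of $f^{l*}R$. Let $\sigma'$ run over the extensions of the latter to $R'$. There are at most $N$ of them, and they satisfy $\sigma'y^{(m+l)}=\sigma y^{(m)}$. Up to sign, $\sigma s_i$ is the $i$-th elementary symmetric function of the numbers $\sigma'P^q$, counted with multiplicity. Hence
\[
\log\|\sigma b\|\le J\Big(\log N+q\max_{\sigma'}\log\|\sigma'P\|\Big),
\]
and the term $\log N$ can be dropped in the non-archimedean case. It follows that
\[
\delta_0(b)\le Jq\,\delta_l(P),\qquad
\E_{m,v}\log\|b\|\le J\big(\log N+qN\,\E_{m+l,v}\log\|P\|\big).
\]
Apply Proposition~\ref{ineq} to the ring $R$, the frame $y$ and the tuple $b$, using the test $\E_m$ and Lemma~\ref{bounds}(2). Letting $m\to\infty$ gives
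\[
\E_{0,v}\log\|b\|\le2^{d+n}J\big(2nc_0\,q\,\delta_l(P)+\log N\big).
\]

Now let $\varphi=\varphi_\zeta\circ f^{l*}:R\to B_\zeta$. By Lemma~\ref{bounds}(3), Lemma~\ref{value} applies to $\varphi$ with $\rho=\exp((C+1)c_v)$, which does not depend on $l$. Therefore
\[
\E_{\emptyset,v}\log\|\varphi(b)\|\le C'Jq\,\delta_l(P)+C_l,
\]
where $C'$ is independent of $l$ and $q$, and $C_l$ is independent of $q$. The number $\varphi_\zeta(P)^q$ is a root of $T^N+\sum\varphi(s_i)T^{N-i}$, so \eqref{eq:root} gives
\[
q\,\E_{\emptyset,v}\log\|\varphi_\zeta(P)\|\le\log2+C'q\,\delta_l(P)+C_l/J.
\]
Divide by $q$ and let $q\to\infty$. Then let $l\to\infty$ and use Lemma~\ref{bounds}(1).
\end{proof}

\section{Rigidity}\label{sec:rigid}

We keep the notation of Section~\ref{sec:max}. For each place $v$, choose $\gamma_v\in k^\times$ with $\log|\gamma_v|_v\le-c_v$, taking $\gamma_v=1$ when $c_v=0$.

\subsection{Common preperiodic points}

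\begin{proof}[Proof of Theorem~\ref{corr}]
Let $\Sigma=\pi^{-1}\Prep(f)\cap\psi^{-1}\Prep(g)$. Fix a place $v$, an integer $l\ge0$ and an index $i$, and put $P=\gamma_vz_i'^{(l)}$. We first check the hypothesis of Proposition~\ref{max}.

Let $u\in R'$ be nonzero. By integrality, $u$ divides a nonzero element $u_0$ of $A[z,z'^{(0)}]\subset\K[Z]$. Since $\Sigma$ is dense, there is a $\xi\in\Sigma$ with $u_0(\xi)\ne0$, and then $\varphi_\xi(u)\ne0$. By Lemma~\ref{finite}, $\varphi_\xi(u)$ divides in $B_\xi$ a nonzero element of $k[t]$. Choose a tuple of roots of unity at which this element does not vanish, and extend the resulting homomorphism $k[t]\to\overline k$ to $B_\xi$. Composing with $\varphi_\xi$ gives a point $x:R'\to\overline k$ whose test detects $u$.

Both sequences $x(z^{(m)})$ and $x(z'^{(m)})$ take finitely many values. So Lemma~\ref{bounds}(3) gives
\[
h_{\E_x}(y^{(m)})\le c_0\quad\text{for all }m,\qquad\E_{x,v}\log\|P\|=0.
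\]
Proposition~\ref{ineq} for the frame $y^{(m)}$ of $R'$, together with Lemma~\ref{bounds}(1), now yields
\[
\E_{m,v}\log\|P\|\le2^{d+n+1}nc_0\,\delta_m(P)\longrightarrow0.
\]

Let $\zeta\in\pi^{-1}\Prep(f)$, and let $S\subset B_\zeta$ be the set of all coordinates $z_i'^{(l)}(\zeta)$ of the $g$-orbit of $\psi(\zeta)$. We must show that $S$ is finite. By Proposition~\ref{max}, at every place $v$ we have almost surely
\begin{equation}\label{eq:orbit}
|\sigma\beta|\le|\gamma_v|_v^{-1}\qquad\text{for all }\beta\in S.
\end{equation}
Let $H=\sum H_\alpha t^\alpha$ be a coefficient of the characteristic polynomial of some $\beta\in S$ for the extension $B_\zeta/k[t]$. By \eqref{eq:orbit}, and by Cauchy's estimate at an archimedean place, $|H_\alpha|_v\le C_v$. Here $C_v$ is independent of $\beta$ and $\alpha$, and equals $1$ for almost all $v$. So the numbers $H_\alpha$ lie in a finite subset of $k$.

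It remains to bound the degree of $H$. Choose a place $v_0$ and $\epsilon\in k^\times$ with $|\epsilon|_{v_0}<1$. The tuple $\epsilon t$ is also a Noether normalization of $A$, and it generates the same ring $k[t]$. Repeating the argument with $\epsilon t$ in place of $t$ gives
\[
|H_\alpha|_{v_0}\le C''|\epsilon|_{v_0}^{|\alpha|},
\]
with $C''$ independent of $\beta$ and $\alpha$. Together with the bounds at the other places, the product formula forces $H_\alpha=0$ once $|\alpha|$ exceeds a constant independent of $\beta$. Thus the elements of $S$ have finitely many characteristic polynomials, and $S$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{corr} with $X=Y=Z$ and with $\pi$ and $\psi$ the identity. Then exchange $f$ and $g$.
\end{proof}

\subsection{Small points}

\begin{proof}[Proof of Theorem~\ref{small}]
Suppose that for some $c$ the set in the statement is dense for every $N$. Take $X=Y=Z$ and $k=\Q$ in Section~\ref{sec:max}. Then $A$ is a number field and $d=0$, so every point $x:R'\to\overline\Q$ defines a test, and $h_{\E_x}(a)$ is the Weil height of the tuple $x(a)$.

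Take $N$ large and divisible by the exponents of the iterates chosen in Section~\ref{sec:max}. We find a constant $c'$ with the following property. For every nonzero $u\in R'$ there are arbitrarily large $N_1,N_2$ and a point $x$ with $x(u)\ne0$ and
\[
h_{\E_x}(z^{(N_1)})\le c',\qquad h_{\E_x}(z'^{(N_2)})\le c'.
\]
Let $P=\gamma_vz_i'^{(l)}$. For $N_1\ge m$ and $N_2\ge l$, inequalities \eqref{eq:contract} and \eqref{eq:compare} give
\[
h_{\E_x}(y^{(m)})\le Cc'+c_0,\qquad\E_{x,v}\log\|P\|\le\lambda^{l-N_2}c'.
\]
So Proposition~\ref{ineq} applies to the frame $y^{(m)}$ with any $\eta>0$, and $\E_{m,v}\log\|P\|=O(\delta_m(P))\to0$. Proposition~\ref{max} then gives \eqref{eq:orbit}, and as before $\Prep(f)\subset\Prep(g)$. By symmetry the two sets are equal, contrary to the hypothesis.
\end{proof}

\subsection{Filled Julia sets}
The filled Julia set $K_f$ of a polynomial map $f$ of $\C^n$ is the set of points with bounded orbit. We use two published results.
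\begin{enumerate}
\item If the topological degree of a dominant rational self-map of $\mathbb P^n_\C$ exceeds its other dynamical degrees, then its isolated periodic points equidistribute to a probability measure that gives no mass to pluripolar sets~\cite{DNT,Guedj}.
\item If $E,K\subset\C^n$ are compact and $E$ is not pluripolar, there is a $C\ge1$ with $\sup_K|H|\le C^{\deg H}\sup_E|H|$ for all polynomials $H$~\cite[Chapter 5]{Klimek}.
\end{enumerate}

\begin{proof}[Proof of Corollary~\ref{julia}]
By Theorem~\ref{main}, it suffices to show that for an expanding $f$, the set $K_f$ is the polynomial hull of the closure $E$ of $\Prep(f)$. Pass to an iterate that satisfies (2) and (3) of Lemma~\ref{criteria} with a common $\lambda$. Then $K_f=\{x:\|f^m(x)\|\le\rho\text{ for all }m\}$ for large $\rho$. So $K_f$ is compact, is polynomially convex, and contains $E$.

Let $H_\infty$ be the hyperplane at infinity. On a resolution of $f^m$, the divisor $f^{m*}H_\infty-\lambda^mH_\infty$ is effective by Lemma~\ref{criteria}(2). Intersecting it with $(f^{m*}H_\infty)^{n-1}$ shows that the topological degree of $f$ is at least $\lambda$ times the $(n-1)$-st dynamical degree. By log-concavity it exceeds all the other dynamical degrees. So $E$ is not pluripolar, by (1).

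Let $P$ be a polynomial with $|P|\le1$ on $E$. Let $N$ be the topological degree of $f^l$, and let $s_i(x)$ be the $i$-th elementary symmetric function of $P^q$ on $f^{-l}(x)$. It is a polynomial of degree at most $iq\lambda^{-l}\deg P$. Preimages of preperiodic points are preperiodic, so $|s_i|\le N^i$ on $E$. Since $f^l(K_f)\subset K_f$, statement (2) and \eqref{eq:root} give
\[
|P|^q\le2N\,C^{q\lambda^{-l}\deg P}\qquad\text{on }K_f.
\]
Take $q$-th roots, and let $q\to\infty$ and then $l\to\infty$. We find that $|P|\le1$ on $K_f$, as required.
\end{proof}

\end{document}
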